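\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
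\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title[Unitarity and parabolic induction]{On unitarity and parabolic induction for $p$-adic Banach representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\neq\Q_p$ be a finite extension of $\Q_p$. We prove that an absolutely irreducible admissible $p$-adic Banach representation of $\GL_2(F)$ with an infinitesimal character is either a subquotient of a principal series or unitary up to twist. For every isotropic, almost simple, simply connected group over $F$, we show that an irreducible admissible Banach representation is a quotient of a proper parabolic induction exactly when its characteristic variety is disconnected in codimension one. We deduce that if its locally analytic vectors are built from finitely many Orlik--Strauch representations, then it is a quotient of a Banach principal series. The last statement is false for $\GL_2(\Q_p)$.
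\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F/\Q_p$ be an extension of finite degree $d$, and let $G=\underline G(F)$ with $\underline G$ connected reductive. We consider admissible Banach representations of $G$ over a finite extension $C$ of $\Q_p$, in the sense of \cite{ST1}. Two kinds of them are prominent. The $p$-adic Langlands program produces unitary representations, which are expected (and often known) to have an infinitesimal character \cite{DPS}. Induction of a finite-dimensional representation $\sigma$ of a parabolic subgroup $P=LN$ produces the Banach principal series $(\Ind_P^G\sigma)^\cts$, which are usually not unitary. Abe and Herzig \cite{AH} studied the irreducibility of the latter through their locally analytic vectors, whose constituents are the representations $\mathcal F_P^G(M,\rho)$ of Orlik--Strauch \cite{OS}.

This paper asks how much of the whole theory the principal series account for. Are there other non-unitary representations? Are there other Banach representations within reach of the Orlik--Strauch functor? For $F\ne\Q_p$ we answer the first question for $\GL_2(F)$ and the second in every rank. There is no condition on $p$.

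\subsection{Non-unitary representations}

A complex supercuspidal representation is unitary up to twist because its matrix coefficients have compact support modulo the center. That argument has no counterpart for Banach representations, but its conclusion survives.

\begin{thm}[Corollary~\ref{cor:GL}]\label{thm:A}
Suppose $F\neq\Q_p$. Let $\Pi$ be an absolutely irreducible admissible Banach representation of $\GL_2(F)$ such that $\Pi^\an$ has an infinitesimal character. After a finite extension of $C$, either $\Pi$ is a subquotient of $(\Ind_B^G\chi)^\cts$ for a character $\chi$ of a Borel subgroup, or a twist of $\Pi$ by a character is unitary.
\end{thm}

Thus, among representations with an infinitesimal character, the essentially non-unitary ones all come from principal series, whose reducibility points are determined in \cite{AH}. Tensor products with algebraic representations give further non-unitary representations, and we show that nothing else appears when $Z(\fg_C)$ acts through a finite-dimensional quotient.

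\begin{thm}[\S\ref{sec:SL2}]\label{thm:B}
Suppose that $F\ne\Q_p$ and that $C$ contains a normal closure of $F$. Let $\Pi$ be an infinite-dimensional irreducible admissible Banach representation of $G=\SL_2(F)$ such that $\Pi^\an$ is killed by an ideal of finite codimension in $Z(\fg_C)$. Then one of the following holds:
\begin{enumerate}
\item $\Pi$ is a quotient of $(\Ind_B^G\sigma)^\cts$ with $\sigma$ finite-dimensional;
\item $\Pi\cong\Pi_0\otimes V$, with $\Pi_0$ irreducible admissible unitary and $V$ irreducible algebraic. If $\Pi^\an$ has an infinitesimal character, then $V$ is trivial.
\end{enumerate}
\end{thm}

We do not prove an analogue of these two theorems in higher rank. The next two hold in any rank. In them $\underline G$ is isotropic, almost simple and simply connected, which is the case to which \cite{AH} reduces the irreducibility problem.

\subsection{A converse to the method of Orlik--Strauch}

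We say that an admissible locally analytic representation is \emph{of Orlik--Strauch type} if it is a closed subrepresentation of some $(\Ind_P^G W\otimes\rho)^\an$ that is stable under multiplication by locally constant functions on $P\backslash G$. Here $W$ is a finite-dimensional continuous representation of $P$, $\rho$ is an admissible smooth representation of $L$, and $P=G$ is allowed. Every $\mathcal F_P^G(M,\rho)$ is of this type, being cut out by differential equations.

\begin{thm}[\S\ref{sec:OS}]\label{thm:C}
Suppose $F\neq\Q_p$, and let $\Pi$ be an irreducible admissible Banach representation of $G$. If $\Pi^\an$ has a finite filtration whose graded pieces are of Orlik--Strauch type, then $\Pi$ is a quotient of $(\Ind_P^G\sigma)^\cts$ for some $P$ and some finite-dimensional $\sigma$.
\end{thm}

The same holds for $\GL_n(F)$ (Corollary~\ref{cor:GL}). For $\GL_2(\Q_p)$ it fails: irreducible trianguline Galois representations give counterexamples \cite{Col,LXZ}. So when $F\neq\Q_p$, the locally analytic vectors of a non-ordinary unitary $\Pi$ can never be assembled from finitely many constituents $\mathcal F_P^G(M,\rho)$, even if $\Pi$ comes from a crystalline Galois representation.

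\subsection{A criterion}

For a $\Z_p$-lattice $\fh\subset\fg$, the reduction of $\Pi$ modulo $p$ has a characteristic variety $\Ch_\fh(\Pi)$, a cone in the dual of $\fh/p\fh$ (\S\ref{sec:ch}). It is equidimensional when $\Pi$ is irreducible. Let $\fg_0$ be the Lie algebra of a special parahoric group scheme.

\begin{thm}[\S\ref{sec:crit}]\label{thm:D}
Suppose $F\ne\Q_p$. For an irreducible admissible Banach representation $\Pi$ of $G$, the following are equivalent:
\begin{enumerate}
\item $\Pi$ is a quotient of $(\Ind_P^G\sigma)^\cts$, with $P\ne G$ and $\sigma$ an irreducible admissible Banach representation of $L$;
\item $\Ch_{\fg_0}(\Pi)$ is not connected in codimension one;
\item $\Ch_\fh(\Pi)$ is not connected in codimension one for some $\fh$.
\end{enumerate}
The implication (3)$\Rightarrow$(1) also holds for $F=\Q_p$.
\end{thm}

Neither unitarity nor an infinitesimal character is assumed. In particular, (1) can be read off from the reduction of $\Pi$ on an arbitrarily small open subgroup.

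\subsection{Sketch of the proofs}

We enlarge the dual of $\Pi$ in codimension two, so that it satisfies a Hartogs theorem. A disconnection of a characteristic variety then gives central idempotents that preserve one fixed lattice. Their $G$-translates form a system of imprimitivity on a compact homogeneous space, which maps to some $G/P$. This proves Theorem~\ref{thm:D}. For Theorem~\ref{thm:C} we show that the characteristic variety is a union of annihilators of parabolic subalgebras. Two of these that differ modulo a uniformizer of $F$ meet in codimension at least $d$.

For Theorem~\ref{thm:B} we follow the constituents of the reduction of $\Pi$ down to smaller and smaller open subgroups. If they all keep splitting, the characteristic variety is of the kind just described. Otherwise one of them stays simple. Localizing at it turns $\Pi$ into a finite-dimensional object, whose lattices we can control. An algebraization lemma carries the resulting bounds back to $\Pi$.

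\subsection{Previous work}

Unitary admissible representations of $\GL_2(\Q_p)$ are classified in \cite{CDP}, and irreducible admissible mod $p$ representations are reduced to supercuspidal ones in \cite{AHHV}. We know of no earlier result that forces unitarity when $F\neq\Q_p$.

Proposition~\ref{prop:split} is modelled on Hartshorne's connectedness theorem \cite{Ha} and on the codimension two theorems of Kashiwara--Kawai for holonomic systems \cite{KK}. The proof of Lemma~\ref{lem:N} imitates Rees's theorem on multiplicities, and Lemma~\ref{lem:chev} is an algebraization statement of Grothendieck--Lefschetz type.

The appendix is close to known results. For $p>2$ and representations of $\GL_2(F)$ with an infinitesimal character, Sorgdrager \cite{So} bounded the dimension by $d$, Ding \cite{Di} proved finiteness over a torus and finite length, and Zhao \cite{Zh} showed that the dimension equals $d$, also for mod $p$ representations satisfying a Casimir condition. Timmins \cite{Ti} had excluded dimension one. We need such a statement for modules over all open subgroups and all $p$, so we prove it. The proof uses Sorgdrager's symbols of Casimir operators and the commutator method of Ardakov--Wei--Zhang \cite{AWZ}.

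\subsection{Notation}

The field $C$ has ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. We write $\ol M=M/\varpi M$. The field $F$ has uniformizer $\pi$, residue field $k_F$, ramification index $e$ and residue degree $f$. Lie algebras, dimensions of groups, and the words ``analytic'' and ``algebraic'' are taken over $\Q_p$, and $\fg_C=\fg\otimes_{\Q_p}C$.

For a compact $p$-adic Lie group $H$ put $\Lambda(H)=\cO[[H]]$ and $\Omega(H)=k[[H]]$, and let $\fm_H\subset\Omega(H)$ be the augmentation ideal. Modules are finitely generated. ``Flat'' and ``torsion'' refer to $\cO$. By \cite{ST1}, $\Pi\mapsto\Pi'$ is an anti-equivalence from admissible Banach representations to $\Lambda(H)[1/p]$-modules with a compatible $G$-action. A \emph{lattice} in $\Pi'$ is a finitely generated $\Lambda(H)$-submodule that spans it, for some compact open $H$.

\section{Connectedness criterion}

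In \S\S\ref{sec:filt}--\ref{sec:hull}, $G$ may be any $p$-adic Lie group.

\subsection{Filtrations}\label{sec:filt}

A lattice $\fh\subset\fg$ is \emph{small} if $[\fh,\fh]\subset p^2\fh$ and $H=\exp\fh$ is a uniform open subgroup. Choose a basis $h_i$ of $H$ and put $b_i=h_i-1$. Give $b_i$ a weight $w_i\in\Z_{>0}$ and $\varpi$ a weight $s\in\Z_{>0}$. After replacing $\fh$ by $p^n\fh$, with $n$ depending only on the $w_i$, we get complete filtrations with polynomial graded rings
\[
\gr\Lambda(H)=k[\epsilon,x],\qquad \gr\Omega(H)=k[x],
\]
where $\epsilon$ and $x_i$ are the symbols of $\varpi$ and $b_i$ (\cite[\S4]{ST2}, \cite[\S4]{So}). Outside the appendix all $w_i$ equal $1$.

The support of $\gr M$, and its multiplicity along each component, do not depend on the good filtration of $M$. The dimension $\dim M$ of the support is determined by the grade of $M$ \cite[III.2.5]{LvO}, so it does not depend on $H$ or on the weights. We call $M$ \emph{pure} if its nonzero submodules all have dimension $\dim M$, and \emph{critical} if its proper quotients all have smaller dimension.

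Let $D_s$ be the completion of $\Lambda(H)[1/p]$. It receives a map from the distribution algebra $D(H)$, and $\gr(D_s\otimes M)=(\gr M)[\epsilon^{-1}]$. We have $(\Pi^\an)'=D(H)\otimes\Pi'$. For unit weights and large $s$, the functor $V\mapsto D_s\otimes_{D(H)}V'$ is exact on admissible locally analytic representations \cite[\S\S3, 4, 7]{ST2}.

\begin{lem}[cf.\ {\cite[\S5]{So}}]\label{lem:gr}
Let $M=\Lambda(H)^a/R$ be flat, with the quotient filtration. Then $\gr M=(\gr\ol M)[\epsilon]$ for $s\gg0$.
\end{lem}

\begin{proof}
Choose finitely many elements of $R$ whose reductions have symbols generating $\gr\ol R$. For large $s$ these are also their own symbols, so $(\gr\ol R)[\epsilon]\subset\gr R$. Choose monomials spanning a complement of $\gr\ol R$ in $k[x]^a$, and let $W$ be the closed $\cO$-span of the same monomials in the $b_i$. Then $R\cap W=0$, as one sees by dividing by a power of $\varpi$ and reducing. If the symbol of some $r\in R$ were not in $(\gr\ol R)[\epsilon]$, successive division would leave a nonzero remainder in $R\cap W$.
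\end{proof}

\subsection{Characteristic varieties}\label{sec:ch}

For any lattice $\fh$ put $\A_\fh=\Spec\Sym(\fh\otimes k)$. For a subspace $\fs\subset\fg$, let $\fs^\perp\subset\A_\fh$ be the zero locus of $\fs\cap\fh$. Let $M$ be a module over some open subgroup. Take $H=\exp(p^n\fh)$, with $n$ a large multiple of $[k:\mathbb F_p]$, and let $\Ch_\fh(M)\subset\A_\fh$ be the support of $\gr\ol M$. This closed set does not depend on $n$, because $\gr\Omega(H^p)=k[x^p]$ and the $|k|$-power Frobenius fixes the underlying space.

For $M\subset\Pi'$ a lattice, we put $\Ch_\fh(\Pi)=\Ch_\fh(M)$ and $\dim\Pi=\dim\ol M$. These do not depend on $M$, and neither do the multiplicities: the reductions of two lattices have finite filtrations with the same graded pieces. In a short exact sequence, the middle variety is the union of the other two. If $\Pi$ is irreducible then $M$ is pure, since the largest submodule of $\Pi'$ of smaller dimension is $G$-stable.

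\begin{lem}\label{lem:frob}
Let $\fh$ be small, let $\fs\subset\fg$ be a subalgebra, and put $H_m=\exp(\fs\cap\fh)H^{p^m}$. Let $X\subset\A_\fh$ be closed, irreducible, and not stable under translation by $\fs^\perp$. There is $c>0$ with the following property. If an $\Omega(H)$-module $T$ is induced from $H_m$ and $X$ is a component of the support of $\gr T$, then the multiplicity along $X$ is at least $cp^m$. For $s\gg m$ the same holds for $\mathbb G_m\times X$ and $D_s$-modules induced from the closure of $\Lambda(H_m)[1/p]$.
\end{lem}

\begin{proof}
Choose coordinates $(x',x'')$, with $x'$ coming from a basis of $\fs\cap\fh$ and $x''=(x''_1,\dots,x''_r)$. The graded ring of $\Omega(H_m)$ is $k[x',x''^{p^m}]$. So for a suitable filtration, $\gr T$ is a pullback along $\phi(x',x'')=(x',x''^{p^m})$, which is flat and radicial of degree $p^{mr}$. The multiplicity is therefore at least $p^{mr}/\deg(X\to\phi X)$. By assumption, the function field of $X$ has transcendence degree $r'<r$ over the subfield generated by $x'$. Choosing a transcendence basis among the $x''_i$ gives $\deg(X\to\phi X)=O(p^{mr'})$. For $D_s$, count $\epsilon$ among the $x'$, and note that $h_i^{p^m}-1$ has symbol $x_i^{p^m}$ when $s\gg m$.
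\end{proof}

\subsection{Hulls}\label{sec:hull}

Let $M$ have grade $c$. Put $E^c=\Ext^c_{\Lambda(H)}(-,\Lambda(H))$ and $M^+=E^cE^c(M)$. This construction commutes with restriction to open subgroups. We use the following consequences of Auslander regularity \cite{Bj,Ve}.

The module $M^+$ is pure. The kernel of $M\to M^+$ is the largest submodule of smaller dimension, and the cokernel has dimension at most $\dim M-2$. Any map whose kernel and cokernel satisfy these bounds induces an isomorphism on $E^c$, hence on hulls. In particular $M^{++}=M^+$, and $M^+$ has no proper pure extension with quotient of dimension at most $\dim M-2$.

It follows that if $M$ is flat, then $M^+$ is flat and $\ol{M^+}$ is pure. Intersecting $M^+$ with $\Pi'$, we see that a pure $\Pi'$ has a lattice with pure reduction.

Put $N=E^c(M)$. Since $\Ext^{c-1}(\gr N,\gr\Lambda(H))=0$, a filtered free resolution of $N$ gives a good filtration of $M^+$ with
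\begin{equation}\label{eq:pure}
\gr M^+\subset\Ext^c(\gr N,\gr\Lambda(H)).
\end{equation}
All associated primes of the right side have height $c$. Together with Lemma~\ref{lem:gr}, this shows that $\Ch_\fh(M)=\Ch_\fh(M^+)$ is equidimensional when $M$ is flat and pure.

Link two components of an equidimensional variety if they meet in codimension one. We call the union of a class for the resulting equivalence relation a \emph{block}. The variety is \emph{connected in codimension one} if it has a single block.

\begin{prop}\label{prop:split}
Let $M=M^+$ be flat and let $\fh$ be any lattice. Over some open subgroup, $M=\bigoplus_XM_X$, where $X$ runs through the blocks of $\Ch_\fh(M)$ and $\Ch_\fh(M_X)=X$. The projectors commute with every endomorphism of $M[1/p]$ that is linear over an open subgroup, and they depend only on $M[1/p]$, $\fh$ and $X$.
\end{prop}

\begin{proof}
Let $X_1$ be a block and $X_2$ the union of the others. Take $\fh$ small and $s$ large, and filter $M$ as in \eqref{eq:pure}. By Lemma~\ref{lem:gr}, $\gr M$ has support $Z_1\cup Z_2$, where $Z_i=\A^1\times X_i$. It has no embedded primes.

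Let $\wt\Lambda$ and $\wt M$ be the graded Rees ring and module, with central parameter $\hbar$. We have $p\in\hbar\wt\Lambda$ and $[\wt\Lambda,\wt\Lambda]\subset\hbar\wt\Lambda$. The binomial formula then shows, by induction on $n$, that every $p^n$-th power is central modulo $\hbar^{n+1}$. Choose homogeneous $a_1,\dots,a_r\in\wt\Lambda$ lifting generators of the ideal of $Z_2$. For a graded module $N$ killed by $\hbar^n$ we can invert the central elements $a_i^{p^n}$, and we set
\[
\Gamma(N)=\ker\Big(\bigoplus_iN_{a_i}\to\bigoplus_{i<j}N_{a_i,a_j}\Big).
\]
This is a left exact functor with values in graded $\wt\Lambda$-modules. The module $\Gamma(\gr M)$ consists of the sections of $\gr M$ off $Z_2$. Since $Z_2$ meets $Z_1$ in codimension at least two, it is finitely generated \cite[5.11.1]{EGA}. It is pure with support $Z_1$.

Put $\wt M_1=\varprojlim_n\Gamma(\wt M/\hbar^n)$, the limit being taken degree by degree. Left exactness gives exact sequences
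\[
0\to\wt M_1\xrightarrow{\hbar^n}\wt M_1\to\Gamma(\wt M/\hbar^n).
\]
So $\wt M_1$ is the Rees module of a separated filtered module $M_1$ with $\gr M_1\subset\Gamma(\gr M)$. As $\Lambda(H)$ is complete, $M_1$ is finitely generated, and it is pure. Define $M_2$ symmetrically. On graded modules, $M\to M_1\oplus M_2$ is injective with cokernel supported on $Z_1\cap Z_2$. Since $M=M^+$, this map is an isomorphism. We have $\Ch_\fh(M_i)\subset X_i$, hence equality, and we continue with $M_2$.

The image of a map $M_X\to M_{X'}$ with $X\ne X'$ has characteristic variety inside $X\cap X'$. It vanishes by purity. This gives the last assertion.
\end{proof}

If $\Pi$ is irreducible and $M\subset\Pi'$ is a lattice, then $G$ acts on $M^+[1/p]$ by transport of structure. This module is the dual of an admissible representation $\Pi^+$. We get a surjection $\Pi^+\to\Pi$ whose kernel has dimension at most $\dim\Pi-2$.

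\subsection{Cocompact and parabolic subgroups}

From now on $\underline G$ is isotropic, almost simple and simply connected. Then $G$ is generated by unipotent elements, is perfect, and has no proper subgroup of finite index.

\begin{lem}\label{lem:kempf}
A closed, cocompact, non-discrete subgroup $S\ne G$ lies in a proper parabolic subgroup.
\end{lem}

\begin{proof}
We work with $\Res_{F/\Q_p}\underline G$. The Lie algebra $\fs$ is neither $0$ nor $\fg$, so the line $\bigwedge^{\dim\fs}\fs\subset\bigwedge^{\dim\fs}\fg$ is not fixed by $G$. Its orbit is compact. Let $W$ be the span of the orbit, and let $\lambda$ be a non-trivial cocharacter over $\Q_p$. The lowest weight of $\lambda$ on $W$ is negative. Apply $\lambda(p)^n$ to a line of the orbit with nonzero component of that weight. In the limit we find a line of the orbit inside that weight space. Hence a generator $v$ of the original line is unstable. Its Kempf parabolic $P(v)$ is proper and defined over $\Q_p$, depends only on the line through $v$, and satisfies $P(gv)=gP(v)g^{-1}$ \cite[\S\S3, 4]{Ke}. So $S$ normalizes $P(v)$, and therefore lies in it.
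\end{proof}

\begin{lem}\label{lem:N}
Let $\sigma$ be an irreducible admissible Banach representation of a parabolic subgroup $P=LN$. Then $N$ acts trivially on $\sigma$.
\end{lem}

\begin{proof}
Let $\delta=\dim\sigma$, and choose a lattice $W\subset\sigma'$ with $\ol W$ pure. For uniform $H$ and an $\Omega(H)$-module $T$ of dimension at most $\delta$, put
\[
\mu_H(T)=\lim_{j\to\infty} j^{-\delta}\dim_kT/\fm_H^jT.
\]
This is additive in $T$, does not decrease when $H$ shrinks, and satisfies $\mu_{H^p}=p^\delta\mu_H$.

Take a small lattice $\mathfrak l_0\oplus\fn_0$ whose group preserves $W$. Put $L_a=\exp(p^a\mathfrak l_0)$ and $P_a=L_a\exp\fn_0$. Choose $z$ central in $L$ with $\Ad(z)\fn_0\subset p\fn_0$. Then $z^aP_az^{-a}\subset P_0^{p^a}\subset P_a$. The two outer groups give $\ol W$ the same multiplicity, because it does not depend on the lattice. By additivity,
\begin{equation}\label{eq:mu}
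\mu_{P_a}(T)=p^{a\delta}\mu_{P_0}(T)
\end{equation}
for every $P_0$-subquotient $T$ of $\ol W$.

Let $I=\ker(\Omega(P_0)\to\Omega(L_0))$, and let $T$ be a critical subquotient of dimension $\delta$. We claim that $IT=0$. If not, $\dim T/IT<\delta$. Put $T_i=I^iT/I^{i+1}T$ and $T_{i,l}=\fm_{L_0}^lT_i/\fm_{L_0}^{l+1}T_i$. Then $\bigoplus T_{i,l}$ is a finitely generated bigraded module over $k[x,y]$, where $x$ comes from $\mathfrak l_0$ and $y$ from $\fn_0$. It has dimension $\delta$, since neither passage to a graded module changes the grade. For fixed $i$, the module $\bigoplus_lT_{i,l}$ has dimension less than $\delta$. So a monomial basis is a finite union of translates of the set of monomials in $u$ of the $y$'s and $v$ of the $x$'s, with $u+v\le\delta$ and $v<\delta$. We have
\[
\dim_kT/\fm_{P_a}^jT\le\sum_{i<j}\dim_kT_i/\fm_{L_a}^jT_i\le\sum_{i<j}\ \sum_{l<p^a(j+\dim L)}\dim_kT_{i,l}.
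\]
Hence $\mu_{P_a}(T)=O(p^{a(\delta-1)})$, contradicting \eqref{eq:mu}.

Being pure, $\ol W$ has a finite filtration by such $T$. Thus a power of $I$ kills $\ol W$, and an open subgroup of $N$ acts trivially on $W/p^2W$. Taking logarithms, $\fn$ acts on $\sigma$ by bounded operators. Let $c_j$ be the supremum of the norms of products of $j$ elements of $\fn_0$. Conjugating by $z$ gives $c_j\le\|z\|\,\|z^{-1}\|\,|p|^jc_j$, so $c_j=0$ for large $j$. Therefore $\sigma^{\fn}\neq0$, and $\sigma^\fn=\sigma$ by irreducibility. An open subgroup of $N$ now acts trivially, and its conjugates by powers of $z$ exhaust $N$.
\end{proof}

Let $K$ be a special parahoric subgroup, with $\cO_F$-Lie algebra $\fg_0$. Bars will denote images in its reductive quotient over $k_F$. Every parabolic subgroup is $K$-conjugate to a standard one, and $P\mapsto\ol P$ is an order-preserving bijection between standard parabolic subgroups. A Weyl group element outside $W_L$ sends some root of $N$ to a root of the opposite radical. So the Bruhat decomposition gives
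\begin{equation}\label{eq:bruhat}
\Ad(g)\ol\fn\not\subset\ol\fp\qquad\text{if $g\in K$ and $\ol g\notin\ol P$.}
\end{equation}

\begin{lem}\label{lem:codim}
Let $\mathfrak u,\fp\subset\fg$ be $F$-subspaces with $\mathfrak u\cap\fg_0\not\subset\fp+\pi\fg_0$. If a closed set $X\subset\A_{\fg_0}$ is stable under translation by $\fp^\perp$, then $\dim(X\cap\mathfrak u^\perp)\le\dim X-d$.
\end{lem}

\begin{proof}
The image of $\mathfrak u\cap\fg_0$ in the free $\cO_F/p$-module $\fg_0/(\fp\cap\fg_0+p\fg_0)$ contains a copy of $\cO_F/p$. So $d$ of the linear forms defining $\mathfrak u^\perp$ are independent on $\fp^\perp$.
\end{proof}

\subsection{A criterion}\label{sec:crit}

\begin{prop}\label{prop:impr}
Let $\Pi$ be irreducible admissible, and suppose that some $\Ch_\fh(\Pi)$ has more than one block. There is a closed cocompact subgroup $S\ne G$ such that:
\begin{enumerate}
\item for each closed subgroup $S'\supset S$, we have $\Pi^+\cong(\Ind_{S'}^G\sigma)^\cts$ for an admissible Banach representation $\sigma$ of $S'$;
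\item $\fs^\perp\subset\Ch_\fh(\Pi)$ for every lattice $\fh$;
\item $S\cap K$ stabilizes a block of $\Ch_{\fg_0}(\Pi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a $K$-stable lattice $M=M^+$ in $(\Pi^+)'$. The projectors of Proposition~\ref{prop:split}, for all lattices $\fh$, commute with each other and preserve $M$. They generate a Boolean algebra $\mathcal B$ on which $G$ acts with open stabilizers. Let $Y$ be its Stone space. For compact open $H\subset K$ the algebra $\mathcal B^H$ is finite, as $M$ is noetherian. So $H\backslash Y$ is finite, and the $G$-orbits are open and closed. By purity, every nonzero submodule of $(\Pi^+)'$ meets the simple module $\Pi'$. Hence $\mathcal B^G=\{0,1\}$ and $Y=G/S$, with $S\neq G$. The base point of $Y$ lies in the support of exactly one projector attached to $\fg_0$, which gives (3).

Let $\Theta\subset\Pi^+$ be the unit ball dual to $M$. Each open and closed $U\subset G/S'$ gives a projector $\mathbf e_U$ of $\Theta$. In this way $\ol\Theta$ is the space of sections of a $K$-equivariant sheaf on $G/S'$. Let $x$ be the base point, and let $\sigma$ be the quotient of $\Pi^+$ by the closure of $\bigcup_{U\not\ni x}\mathbf e_U\Pi^+$. The group $S'$ acts on $\sigma$. As the $\mathbf e_U\Theta$ are direct summands, the image of $\Theta$ in $\sigma$ reduces to the stalk $\ol\sigma$ at $x$. The $G$-map
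\[
\Pi^+\to(\Ind_{S'}^G\sigma)^\cts,\qquad v\mapsto(g\mapsto gv),
\]
commutes with the projectors. On the summand for the orbit $Kx$ it is an isomorphism modulo $\varpi$, since an equivariant sheaf on $Kx$ is induced from its stalk. Hence it is an isomorphism on that summand, and everywhere by translation. For open $H\subset K$ the space $\ol\sigma^{S'\cap H}$ embeds in $\ol\Theta^H$, so $\sigma$ is admissible. This proves (1).

Take $S'=S$ and $H=\exp(p^n\fh)$ with $n$ large. As $\ol\sigma^{S\cap H}\ne0$, the module $\ol M$ surjects onto $\Omega(H)\otimes_{\Omega(S\cap H)}k$, whose characteristic variety is $\fs^\perp$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Assume (3), and take $S$ as above. If $S$ were discrete, then $\Ch_\fh(\Pi)$ would be all of $\A_\fh$, which is irreducible. So $S$ lies in a proper parabolic $P$ by Lemma~\ref{lem:kempf}, and $\Pi^+=(\Ind_P^G\sigma)^\cts$.

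Let $\tau\subsetneq\sigma$ be closed and $P$-stable. If $(\Ind_P^G\tau)^\cts$ surjected onto $\Pi$, then $(\Ind_P^G\sigma/\tau)^\cts$ would be a nonzero quotient of $\Pi^+$ of smaller dimension, contradicting purity. So it maps to zero. The same then holds for the closure $\tau_0$ of the sum of all such $\tau$. Thus $\sigma/\tau_0$ is irreducible and its induction surjects onto $\Pi$. By Lemma~\ref{lem:N} it is a representation of $L$, which gives (1).

Assume (1). Let $I=(\Ind_P^G\sigma)^\cts$ and $H=\exp(p^n\fg_0)$. Since $G=PK$, the module $I'$ is a finite sum of $K$-translates of $\Lambda(H)\otimes_{\Lambda(H\cap P)}\sigma'$. This last module is pure, because induction is exact and commutes with $E^c$. Its characteristic variety $X$ is the inverse image of that of $\sigma$. So $X$ is stable under translation by $\fp^\perp$ and lies in $\fn^\perp$.

Let $J\subsetneq K$ be the inverse image of $\ol P$. By \eqref{eq:bruhat} and Lemma~\ref{lem:codim}, $gX$ and $g'X$ meet in codimension at least $d\ge2$ whenever $gJ\ne g'J$. As $\Pi'\subset I'$, the variety $\Ch_{\fg_0}(\Pi)$ is a nonempty $K$-stable union of components of $\bigcup_ggX$. It therefore has at least $[K:J]$ blocks. This gives (2), and (2) implies (3).
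\end{proof}

\section{Applications}

Throughout this section $d\ge2$.

\subsection{Rational characteristic varieties}

\begin{prop}\label{prop:rat}
Let $\Pi$ be irreducible admissible. Suppose that for every lattice $\fh$, each component of $\Ch_\fh(\Pi)$ is $\fp^\perp$ for some parabolic subgroup $P$. Then $\Pi$ is a quotient of $(\Ind_P^G\sigma)^\cts$ for some $P$ and some finite-dimensional $\sigma$.
\end{prop}

\begin{proof}
Let $\delta=\dim\Pi$. If $\delta=0$ then $\Pi$ is finite-dimensional, so assume $\delta>0$. The parabolic subalgebras that occur lie in the compact set $\mathcal P$ of those of codimension $\delta$. By Lemma~\ref{lem:codim}, all $\fp$ belonging to one block of $\Ch_{\fg_0}(\Pi)$ have the same reduction modulo $\pi$. By \eqref{eq:bruhat}, the stabilizer of that block in $K$ maps into the corresponding $\ol P$. So there are several blocks, and Proposition~\ref{prop:impr} provides a subgroup $S$.

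Choose lattices $\fs_0$ in $\fs$ and $\mathfrak c_0$ in a complement, and put $\fh_j=\fs_0\oplus p^j\mathfrak c_0$. By Proposition~\ref{prop:impr}(2) there is $\fp_j\in\mathcal P$ with $\fp_j\cap\fh_j\subset\fs_0+p\fh_j$. Every primitive vector of $\fp_j\cap\fh_j$ is then a primitive vector of $\fs_0$ plus an element of $p^{j+1}\mathfrak c_0$. So a limit point of the $\fp_j$ lies in $\fs$. It follows that $\fs$ is the Lie algebra of a parabolic subgroup $Q$ with $\dim G/Q\le\delta$. Conjugating by $K$, we may take $Q$ standard.

The group $S$ is open and cocompact in $Q$, so it has finite index and contains all root subgroups of $Q$. By Proposition~\ref{prop:impr}(3), the root subgroups of $\ol Q$ lie in $\ol P$ for some $\fp\in\mathcal P$. Hence $\ol Q\subset\ol P$ and $\dim G/Q=\delta$. Write $\Pi^+=(\Ind_Q^G\sigma)^\cts$. Its dimension is $\dim\sigma+\dim G/Q$, so $\sigma$ is finite-dimensional.
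\end{proof}

\subsection{Representations of Orlik--Strauch type}\label{sec:OS}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We check the hypothesis of Proposition~\ref{prop:rat}. We may scale $\fh$ so that $H\cap P=\exp(\fh\cap\fp)$ for all parabolic subgroups $P$. Let $V_i\subset(\Ind_{P_i}^GW_i\otimes\rho_i)^\an$ be the graded pieces of $\Pi^\an$. Each is a finite direct sum of $H$-representations $V_{i,x}$, indexed by the orbits $xH\subset P_i\backslash G$.

Let $X$ be a component of $\Ch_\fh(\Pi)$, of multiplicity $\mu$. By Lemma~\ref{lem:gr}, for every large $s$ there is $(i,x)$ such that $\mathbb G_m\times X$ is a component of the support of $\gr(D_s\otimes V_{i,x}')$, of multiplicity at most $\mu$. One pair $(i,x)$ works for infinitely many $s$ for which $\log(1+b)$ has a monomial symbol. Let $P$ be the stabilizer of $x$.

Evaluation at $x$ gives functionals that generate a dense submodule of $V_{i,x}'$. Submodules of $D_s\otimes V'_{i,x}$ are closed, so finitely many of these functionals generate it. The algebra $\fp$ acts on them through the finite-dimensional representation $W_i'$. Hence for each basis element $h_l\in H\cap P$ they are killed by a fixed nonzero polynomial in $\log h_l$. For large $s$ as above, its symbol is a unit times a power of $x_l$. Therefore $X\subset\fp^\perp$.

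On the other hand, $V_i$ is stable under locally constant functions. So $V_{i,x}$ is induced from $(H\cap P)H^{p^m}$ for every $m$. As the multiplicity is at most $\mu$, Lemma~\ref{lem:frob} shows that $X$ is stable under translation by $\fp^\perp$. Thus $X=\fp^\perp$.
\end{proof}

\subsection{The group $\SL_2(F)$}\label{sec:SL2}

Let $G$, $C$ and $\Pi$ be as in Theorem~\ref{thm:B}. Put
\[
u_1=\begin{pmatrix}0&1\\ \pi&0\end{pmatrix},\qquad
u_2=\begin{pmatrix}0&1\\ -\pi&0\end{pmatrix},\qquad
u_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \fa_\nu=Fu_\nu .
\]
Call a $\Lambda(H)$-module \emph{holonomic} if it is finitely generated over $\Lambda(A)$ for each closed subgroup $A\subset H$ whose Lie algebra is $G$-conjugate to $\fa_1$ or $\fa_2$. The condition is stable under subquotients, extensions, restriction to open subgroups and conjugation. By Lemma~\ref{lem:torus} it can be read off from characteristic varieties, so it passes to hulls. The appendix proves two facts:
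\begin{itemize}
\item lattices in $\Pi'$ are holonomic (Proposition~\ref{prop:casimir});
\item a holonomic torsion module is finite or has dimension $d$ (Proposition~\ref{prop:gap}).
\end{itemize}

For $H$ open and pro-$p$, let $\cC_H$ be the category of holonomic torsion modules modulo finite ones. Its objects have finite length, by additivity of multiplicities. Because $d\ge2$, the hull inverts maps with finite kernel and cokernel, and $T\to T^+$ is such a map. Hence
\begin{equation}\label{eq:hom}
\Hom_{\cC_H}(T_1,T_2)=\Hom_{\Lambda(H)}(T_1,T_2^+),
\end{equation}
and $T\mapsto T^+$ is left exact on $\cC_H$.

\begin{lem}\label{lem:simple}
Let $T$ be simple in $\cC_H$, and let $H'\subset H$ be open and normal. Then $\End_{\cC_H}(T)$ is a finite field, and $T$ is semisimple and multiplicity free in $\cC_{H'}$. Non-isomorphic simple objects of $\cC_H$ have no common constituent in $\cC_{H'}$.
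\end{lem}

\begin{proof}
By \eqref{eq:hom}, the division ring $\End_{\cC_H}(T)$ acts on the finite nonzero group $T^+/\fm_HT^+$. So it is finite. Semisimplicity is Clifford's argument. The simple subobjects of an isotypic component form a finite projective space, whose cardinality is prime to $p$. One of them is therefore fixed by the stabilizer of the component, and simplicity of $T$ forces it to be the whole component. Finally, if $\Hom_{\cC_{H'}}(T_1,T_2)\ne0$, then the $p$-group $H/H'$ has a nonzero fixed vector in it.
\end{proof}

\begin{lem}\label{lem:chev}
Let $M$ be a flat holonomic $\Lambda(H)$-module, and let $M\supset M_1\supset M_2\supset\cdots$ be $H$-stable lattices in $M[1/p]$, each with infinite image in $\ol M$. Then some nonzero submodule of $M$ has finite image in every $M/M_n$.
\end{lem}

\begin{proof}
In $\cC_H$, the object $Q_j=M/(M_n+\varpi^jM)$ does not depend on $n\gg_j0$. We have $Q_{j+1}/\varpi^j=Q_j$, and $Q_1$ has smaller length than $\ol M$. The quotients $\varpi^jQ_{j+1}$ of $Q_1$ become constant for $j\ge a$, say. Put $R_j=\varpi^aQ_{j+a}$. Then the sequences $0\to R_j\xrightarrow{\varpi}R_{j+1}\to R_1\to0$ are exact.

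By left exactness, $R=\varprojlim R_j^+$ is flat and $\ol R\subset R_1^+$. It is $\varpi$-adically separated, so it is finitely generated. Multiplication by $\varpi^a$ gives a map $M\to R$. This map is not injective, because $\ol R$ has smaller length than $\ol M$. If $M'$ is its kernel, then $\varpi^aM'$ maps to zero in every $Q_j$. Each $M/M_n$ is a quotient of some $Q_j$ in $\cC_H$.
\end{proof}

Let $Y_H$ be the finite set of simple constituents in $\cC_H$ of the reduction of a lattice in $\Pi'$. It does not depend on the lattice. By Lemma~\ref{lem:simple}, $Y_H=H\backslash Y_{H'}$ for $H'$ normal in $H$. So $G$ acts continuously on $Y=\varprojlim Y_H$, with finitely many orbits, all open and compact. A point $y\in Y$ is a compatible family of simple objects $T_{y,H}$.

\begin{prop}\label{prop:case1}
If $G$ has no fixed point in $Y$, then Theorem~\ref{thm:B}(1) holds.
\end{prop}

\begin{proof}
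Let $X$ be a component of $\Ch_\fh(\Pi)$; it has dimension $d$. There is $y\in Y$ with $X\subset\Ch_\fh(T_{y,H})$ for all $H=\exp(p^n\fh)$, $n\gg0$. Let $S$ be the stabilizer of $y$, and fix a large $n$. By Lemma~\ref{lem:simple}, $T_{y,H}$ is induced from $(S\cap H)H^{p^m}$ for every $m$, up to finite modules. Lemma~\ref{lem:frob} gives $\fs^\perp\subset X$, so $\dim\fs\geq2d$. By Lemma~\ref{lem:kempf}, $\fs$ is the Lie algebra of a Borel subgroup, and then $X=\fs^\perp$. Now apply Proposition~\ref{prop:rat}.
\end{proof}

For the rest of this subsection, suppose that $G$ fixes a point of $Y$. This gives an object $T$ that is simple over all small $H$, and is isomorphic to each of its $G$-conjugates over a small enough $H$. The union $\mathbb F$ of the fields $\End_{\cC_H}(T)$ is algebraic over $k$. The group $G$ acts on $\mathbb F$, and does so trivially, being perfect. As $\mathbb F^H=\End_{\cC_H}(T)$, the field $\mathbb F$ is finite.

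Let $\mathcal D$ be the quotient of $\varinjlim_H\cC_H$ by the objects in which $T$ does not occur. Its objects have finite length, and its only simple object is $T$, with endomorphism ring $\mathbb F$. By Gabriel \cite[Ch.~IV]{Ga} there is an $\cO$-linear equivalence $\Phi$ from $\mathcal D$ to the finite discrete modules over a profinite $\cO$-algebra $\mathcal R$. For holonomic $M$, put
\[
\Phi(M)=\varprojlim\Phi(M/\varpi^nM),\qquad\Phi(M[1/p])=\Phi(M)[1/p].
\]
This functor is exact, and $\Phi(M[1/p])$ is finite-dimensional over $C$. Subobjects in $\mathcal D$ lift to submodules. So every $\mathcal R$-stable lattice in $\Phi(M[1/p])$ comes from a lattice in $M[1/p]$.

Now let $\mathcal M$ be the dual of an admissible representation of $G$ whose lattices are holonomic. Conjugation by $g\in G$ is an autoequivalence of $\mathcal D$, and $g$ identifies $\mathcal M$ with its conjugate. Hence $G$ acts compatibly on the set of $\mathcal R$-stable lattices in $\Phi(\mathcal M)$, on the set of its $\mathcal R[1/p]$-submodules, and on the algebra $\End_{\mathcal R}\Phi(\mathcal M)$. The last action is continuous, since each morphism of $\mathcal D$ is defined over an open subgroup.

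\begin{lem}\label{lem:phi}\
\begin{enumerate}
\item Every $G$-stable submodule $N\subset\Phi(\mathcal M)$ equals $\Phi(\mathcal N)$ for a $G$-submodule $\mathcal N\subset\mathcal M$.
\item If $\mathcal M$ and $\Phi(\mathcal M)$ are both simple, then $\mathcal M$ has a $G$-stable lattice.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\mathcal N$ be the sum of all submodules of $\mathcal M$, over all open subgroups, that $\Phi$ maps into $N$. It is $G$-stable, and $\Phi(\mathcal N)\subset N$ by noetherianity. Dividing by it, we may assume $\mathcal N=0$, and we must show that $N=0$.

Fix an $H$-stable lattice $M$, and choose lattices $M_n\subset M$ with $\Phi(M_n)=(N\cap\Phi(M))+\varpi^n\Phi(M)$. By taking finite intersections we make them $H$-stable and decreasing. If $N\ne0$, Lemma~\ref{lem:chev} gives a nonzero submodule $M'$ with $\Phi(M')\subset\bigcap\Phi(M_n)\subset N$. This contradicts $\mathcal N=0$.

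(2) Choose $M$ with $\ol M$ pure. The simple module $\Phi(\mathcal M)$ has only finitely many $\mathcal R$-stable lattices up to homothety. The relative length of $\Phi(gM)$ and $\Phi(M)$ defines a homomorphism $G\to\Z$, which is zero. So there is $c$ with $\Phi(gM)\subset\varpi^{-c}\Phi(M)$ for all $g$.

Put $M_\infty=\sum_ggM$ and $M_n=M\cap\varpi^nM_\infty$. Each $M_n$ is finitely generated, so $\Phi(M_n)\subset\varpi^{n-c}\Phi(M)$. No nonzero submodule of $\mathcal M$ is killed by $\Phi$, because the sum of all such submodules is $G$-stable. By Lemma~\ref{lem:chev}, some $M_n$ has finite, hence zero, image in $\ol M$. This means $\varpi^nM_\infty\subset\varpi M$, so $M_\infty$ is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:case1} we may assume that we are in the situation above. By Lemma~\ref{lem:phi}(1), the nonzero module $\Phi(\Pi')$ has no proper nonzero $G$-stable submodule. Its socle is $G$-stable. So is each isotypic component of the socle, as $G$ has no non-trivial finite quotient. Thus $\Phi(\Pi')$ is semisimple and isotypic. The algebra $\cE=\End_{\mathcal R}\Phi(\Pi')$ is therefore simple, and $\cE^G$ is a division algebra.

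Finite-dimensional continuous representations of $G$ are algebraic, so $\cE^G=\cE^\fg$. Derivations of $\cE$ are inner and $\fg$ is semisimple. Hence $\fg$ acts by commutators, through a homomorphism $U(\fg_C)\to\cE$. The image is a product of algebras $\End_C(V)$, with $V$ irreducible algebraic, and its commutant is $\cE^G$. So there is only one factor, and
\[
\cE=\End_C(V)\otimes_C\cE^G.
\]
In particular $\Phi(\Pi')$ has length $\dim_CV$.

Small subgroups act trivially on a lattice of $V'$ modulo $\varpi^n$. Therefore $\Phi(\Pi'\otimes V')=\Phi(\Pi')\otimes V'$, and $G$ acts diagonally on its endomorphism algebra $\cE\otimes\End_C(V')$. The projector of $V\otimes V'$ onto its invariant line is a $G$-fixed idempotent of that algebra, with simple image. Apply Lemma~\ref{lem:phi}(1) to its kernel. We obtain a $G$-quotient of $\Pi'\otimes V'$ on which $\Phi$ is simple. Let $\Pi_0'$ be a simple quotient of it.

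By adjunction $\Pi'$ embeds in $\Pi_0'\otimes V$. Hence $\Phi(\Pi_0')$ is nonzero, so it is simple, and $\Pi_0$ is unitary by Lemma~\ref{lem:phi}(2). Comparing lengths, the cokernel $\mathcal Q$ of the embedding satisfies $\Phi(\mathcal Q)=0$. If $\mathcal Q$ were nonzero, then $\Pi_0'$ would embed in $\mathcal Q\otimes V'$, which is impossible. Since $V\cong V'$, we conclude that $\Pi\cong\Pi_0\otimes V$.

Finally, write $\fg_C=\bigoplus_\tau\fg_\tau$, over the embeddings $\tau\colon F\to C$. Suppose that $\Pi^\an=\Pi_0^\an\otimes V$ has an infinitesimal character and that $\fg_\tau$ acts non-trivially on $V$. Up to a scalar, the Casimir element $c_\tau$ acts as $c_\tau\otimes1+2\sum_iv_i\otimes v^i$, for dual bases $v_i$ and $v^i$ of $\fg_\tau$. The operators $1$ and $v^i$ are linearly independent on $V$. So $\fg_\tau$ kills $\Pi_0^\an$, and $\Pi_0$ is finite-dimensional by Proposition~\ref{prop:casimir}(2). This is a contradiction.
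\end{proof}

\subsection{The group $\GL_n(F)$}

\begin{cor}\label{cor:GL}
Theorem~\ref{thm:A} holds. Theorem~\ref{thm:C} holds for absolutely irreducible admissible representations of $\GL_n(F)$.
\end{cor}

\begin{proof}
Let $\Pi$ be such a representation, $G_1=\SL_n(F)$, and $Z$ the center of $\GL_n(F)$. By \cite{DS}, $\Pi$ has a central character. The group $ZG_1$ is normal of finite index. So $\Pi|_{G_1}$ is admissible, has the same locally analytic vectors, and is a finite direct sum of conjugates of an irreducible $\Pi_1$ \cite[\S2.1]{BS}.

Suppose that $\Pi_1$ is a quotient of $(\Ind_{P\cap G_1}^{G_1}\sigma)^\cts$, with $\sigma$ finite-dimensional and irreducible. Extend $\sigma$ to $Z(P\cap G_1)$ by the central character and induce it to $P$. By Frobenius reciprocity, $\Pi$ is a quotient of the resulting principal series.

In the setting of Theorem~\ref{thm:C}, the argument of \S\ref{sec:OS} applies to $\Pi|_{G_1}$, as it uses neither irreducibility nor the admissibility of the $\rho_i$. So Proposition~\ref{prop:rat} applies to $\Pi_1$, and we are done.

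In the setting of Theorem~\ref{thm:A}, enlarge $C$ and apply Theorem~\ref{thm:B} to $\Pi_1$. Finite-dimensional representations embed in principal series, and after enlarging $C$ a finite-dimensional representation of $B$ is filtered by characters. This leaves the case where $\Pi_1$ is unitary. Then $\Pi|_{G_1}$ is unitary. After an unramified twist the central character is unitary too, so $ZG_1$ acts boundedly, and hence so does $\GL_2(F)$.
\end{proof}

\appendix

\section{A dimension gap for $\SL_2(F)$}

We keep the notation of \S\ref{sec:SL2} and fix an embedding $\tau\colon F\to C$. For a small $\cO_F$-lattice $\fh$, put $A_\nu=\exp(\fh\cap\fa_\nu)$. Finite generation over $\Lambda(A_\nu)$ does not depend on $\fh$. We write $u_{\nu,\tau}$ for the component of $u_\nu$ in $\fg_\tau$, and normalize the Casimir element as
\[
c_\tau=u_{1,\tau}^2-u_{2,\tau}^2+\tau(\pi)u_{3,\tau}^2 .
\]

\begin{prop}\label{prop:casimir}
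Let $\Pi$ be admissible and let $M\subset\Pi'$ be a lattice.
\begin{enumerate}
\item If a nonzero polynomial in $c_\tau$ kills $\Pi^\an$, then $M$ is holonomic.
\item If $\fg_\tau$ kills $\Pi^\an$, then $\Pi$ is finite-dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha_1,\dots,\alpha_f$ be a $\Z_p$-basis of $W(k_F)$, with dual basis $\alpha_l^*$. The basis $\pi^i\alpha_l$ of $F$, $0\le i<e$, has trace-dual basis $\gamma_i\alpha_l^*$. The Eisenstein equation of $\pi$ gives $v_F(\gamma_i)=v_F(\gamma_0)-i$. Let $H$ have basis $1+b_{\nu il}=\exp(p^n\pi^i\alpha_lu_\nu)$, with $n$ large. Then
\[
p^nu_{\nu,\tau}=\sum_{i,l}\tau(\gamma_i\alpha_l^*)\log(1+b_{\nu il}).
\]

Choose a strictly convex function $w$ on $\frac12\Z$ with $w(m+e)=pw(m)$, taking positive integer values for $m\ge-\frac12$. One gets such a function by approximating a large multiple of $p^{m/e}$ on one period. Give $b_{1il}$ and $b_{2il}$ the weight $w(i)$, and give $b_{3il}$ the weight $w(i-\frac12)$.

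Only the terms $p^{-j}b_{\nu il}^{p^j}$ of the logarithms can contribute to symbols. Label such a term by $m=i+ej$ if $\nu\le2$, and by $m=i+ej-\frac12$ if $\nu=3$. Let $s'$ be the degree of $\tau(\pi)$, a fixed multiple of $s$. The square of a term with label $m$ enters $c_\tau$ in degree $2(w(m)-ms')$, up to a constant independent of $m$ and $\nu$. The gaps between successive slopes of $w$ tend to infinity. So every large $m$ is the unique minimizer of this degree for some large $s$. For this $s$, put
\[
\ell_\nu=\sum_l\ol{\tau(\alpha_l^*)}\,x_{\nu il}^{p^j}.
\]
Up to units, $u_{\nu,\tau}$ has symbol $\ell_\nu$ for those $\nu$ that admit the label $m$. The symbol of $c_\tau$ is $\ell_1^2-\ell_2^2$ if $m\in\Z$, and $\ell_3^2$ otherwise. The degree of $c_\tau$ divided by $s$ tends to $-\infty$, so the symbol of a fixed polynomial in $c_\tau$ is a power of that of $c_\tau$, up to a unit.

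By Lemma~\ref{lem:gr}, the symbol of an element that kills $D_s\otimes M$ kills $(\gr\ol M)[\epsilon^{\pm1}]$. For fixed $\nu$ and $i$, the vanishing of $\ell_\nu$ for $f$ consecutive values of $j$ forces all $x_{\nu il}$ to vanish. In case (2), the support of $\gr\ol M$ is therefore contained in the origin. In case (1), it meets each of $\{x_{1il}=0\}$ and $\{x_{2il}=0\}$ only at the origin. So $M$ is finitely generated over $\Lambda(A_1)$ and $\Lambda(A_2)$. Applying this to the lattices $gM$ gives the same for their conjugates.
\end{proof}

\begin{lem}\label{lem:torus}
An $\Omega(H)$-module $T$ is finitely generated over $\Omega(A_\nu)$ if and only if $\Ch_\fh(T)\cap\fa_\nu^\perp\subset\{0\}$ for some $\cO_F$-lattice $\fh$. In that case its dimensions over $H$ and over $A_\nu$ agree.
\end{lem}

\begin{proof}
The condition on $\Ch_\fh(T)$ says that $\gr T$ is finite over $\gr\Omega(A_\nu)$. This implies finite generation and the equality of dimensions. Conversely, let $t_1,\dots,t_r$ generate $T$ over $\Omega(A_\nu)$. For large $j$ we have $(h-1)t_i\in\fm_{A_\nu}^2T$ for all $h\in H^{p^j}$. For the uniform group $A_\nu H^{p^j}$, the variables coming from $H^{p^j}$ then kill $\gr T$.
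\end{proof}

\begin{prop}\label{prop:gap}
An infinite torsion $\Lambda(H)$-module $T$ that is finitely generated over $\Lambda(A_1)$ and $\Lambda(A_2)$ has dimension $d$.
\end{prop}

\begin{proof}
Passing to a quotient of the same dimension, we may assume that $T$ is killed by $\varpi$ and critical. By Lemma~\ref{lem:torus}, it suffices to show that $\Omega(A_1)$ acts faithfully. The same lemma lets us assume that $H=\exp\fh$, where $\fh$ is a small $\cO_F$-lattice such that a component $X$ of $\Ch_\fh(T)$ is not contained in $\fa_2^\perp$. Let $\mathfrak q$ be the ideal of $X$, and put $\fa=\fh\cap\fa_2$. Let $j\geq0$ be maximal such that $\pi^j\fa$ does not vanish on $X$. Restriction to $X$ is a nonzero additive map $\lambda\colon\pi^j\fa/\pi^{j+1}\fa\to k(X)$.

Let $T_X$ be the microlocalization of $T$ at the elements whose symbol is not in $\mathfrak q$ \cite[\S2]{AWZ}. Its filtration is separated, and $\gr T_X$ is the homogeneous localization of $\gr T$, which is killed by some $\mathfrak q^r$. As $T$ is critical, it embeds in $T_X$.

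For large $i$, let $U_i=\exp(\pi^i\cO_Fu_1)$, and let $J_i\subset\Omega(U_i)$ be the annihilator of $T$. Suppose that these ideals are nonzero. A homomorphism $\chi\colon U_i\to\mathbb F_p$ defines a derivation $\partial_\chi(a)=\chi(a)a$ of $\Omega(U_i)$. If $J_i$ is stable under the $\partial_\chi$ with $\chi(U_{i+1})=0$, then decomposing into eigenspaces gives $J_i=J_{i+1}\Omega(U_i)$. This cannot hold for all large $i$, since $\bigcap_{i'}\fm_{U_{i'}}\Omega(U_i)=0$. Fix a large $i$ for which it fails.

Choose a basis $a_l=\exp(\beta_lu_1)$ of $U_i$ such that $a_1,\dots,a_f$ give a basis of $U_i/U_{i+1}$ and the others lie in $U_{i+1}$. Let $\partial_l$ be the dual derivations. There are $\theta\in J_i$ and $t\in T$ such that the elements $t_l=(\partial_l\theta)t$ with $l\le f$ are not all zero.

Take $y\in F$ with $2y\pi^i\cO_Fu_2=\pi^j\fa$, and put $g=\exp(p^nyu_3)$ for large $n$. We have $[u_3,u_1]=2u_2$, and $i$ is large. So
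\[
ga_lg^{-1}a_l^{-1}=h_l^{p^n},\qquad\text{where}\quad \log h_l\equiv2y\beta_lu_2\pmod{p\fh}.
\]
Let $I=\fm_{H^{p^n}}\Omega(H)\subset\fm_H^{p^n}$. As $H$ acts trivially on $H^{p^n}/H^{p^{n+1}}$, the map $a\mapsto gag^{-1}a^{-1}-1$ is a homomorphism $U_i\to I/I^2$. Hence $g\theta g^{-1}-\theta\equiv\sum_l(h_l-1)^{p^n}\partial_l\theta$ modulo $I^2$. The left side kills $T$, so
\[
\sum_l(h_l-1)^{p^n}t_l\in\fm_H^{2p^n}T.
\]

For $l>f$, the degree one part of $h_l-1$ lies in $\mathfrak q$. So $(h_l-1)^{p^n}$ raises degrees in $T_X$ by at least $p^n+\lfloor p^n/r\rfloor$. For large $n$ the displayed relation therefore gives a relation between the symbols of those $t_l$, $l\le f$, that have minimal degree in $T_X$. Map the module generated by these symbols non-trivially to $k(X)$. We obtain $z_1,\dots,z_f\in k(X)$, not all zero and independent of $y$ and $n$, such that
\[
\sum_{l\le f}\lambda(2y\beta_lu_2)^{p^n}z_l=0 .
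\]

Identify the source of $\lambda$ with $k_F$, so that the arguments become $\ol y\,\ol\beta_l$. Here the $\ol\beta_l$ form a basis of $k_F$ over $\mathbb F_p$, and $\ol y\in k_F^\times$ is arbitrary. Write $\lambda=\sum_\kappa\lambda_\kappa\kappa$, over the embeddings $\kappa$ of $k_F$ into an algebraic closure of $k(X)$. Choose $\kappa$ with $\lambda_\kappa\ne0$. Independence of characters in $\ol y$ gives $\sum_l\kappa(\ol\beta_l)^{p^n}z_l=0$ for all large $n$. As $n$ varies, $\kappa^{p^n}$ runs through all embeddings. Hence all $z_l$ vanish, a contradiction.
\end{proof}

\end{document}
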